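# Positivity of adjoint transcendental classes along foliations and distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Păun proved that positivity of an adjoint class $c_1(K_{X/Y})+\{\beta\}$ along the fibres of a Kähler fibration propagates to the total space, because the fibrewise twisted Kähler–Einstein metrics vary plurisubharmonically. We extend this theorem in two ways. The fibration is replaced by a holomorphic distribution of any rank, possibly singular and not necessarily integrable. The form $\beta$ is replaced by an arbitrary closed positive current. For nef classes, this also extends Brunella's theorem on the leafwise Poincaré metric to foliations of every rank. The proof uses a Monge–Ampère type equation on the total space.

## 1. Introduction

### 1.1. Previous results

Let $p:X\to Y$ be a surjective holomorphic map of compact Kähler manifolds, and let $W\subsetneq Y$ be an analytic set containing its critical values. Let $\beta$ be a smooth closed semipositive $(1,1)$-form on $X$. Păun [P, Theorem 1.1] proved:

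> If $c_1(K_{X_y})+\{\beta\}|_{X_y}$ is Kähler for all $y\notin W$, then $c_1(K_{X/Y})+\{\beta\}$ contains a closed positive current which is smooth over $Y\setminus W$.

Following Schumacher [Sc], he showed that the solutions of $\operatorname{Ric}\omega_y=-\omega_y+\beta$ on the fibres vary plurisubharmonically (psh). The strongest later results known to me are the following.

- **Singular twists.** Guenancia [G] allowed conic singularities along a normal crossing divisor, and Fu–Han–Zou [FHZ] allowed mixed singularities. Cao–Guenancia–Păun [CGP] treated fibres of general type. They conjectured a version for singular twisting currents and proved it when the Lelong numbers vanish.
- **Big classes.** Li–Păun–Wang–Zhou [LPWZ, Theorem 1.3] proved psh variation for smooth Kähler families when $\beta$ is a Kähler form and the fibre classes are big. Liu–Wan [LW] added a klt boundary with relative normal crossings. Both papers use the minimal model program of Hacon–Xie [HX]. For pseudo-effectivity of relative canonical bundles, see also [CP, HX].
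- **Noncompact fibres.** Psh variation is known for certain families of pseudoconvex domains and complete manifolds [Ch, DT].
- **Foliations by curves.** Brunella [B1, B2] proved psh variation of the leafwise Poincaré metric on compact Kähler manifolds. Cao–Păun [CP, §1] describe this as a wide generalization of the known statements, and point out that it applies only to foliations by curves.

Except in rank one, all these variation theorems need a fibration. We remove that requirement.

### 1.2. Setting

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and identify $\frac{i}{2\pi}\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$ with the Hermitian form $(g_{j\bar k})$. Let $(X,\omega)$ be a connected Kähler manifold of dimension $n$.

A *distribution* is a saturated coherent subsheaf $V\subset T_X$ of rank $r\ge1$. It is a *foliation* if it is closed under the Lie bracket. Its canonical bundle is $K_V=(\Lambda^rV)^*$, and the inclusion $V\subset T_X$ defines a section
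$$\xi\in H^0(X,\Lambda^rT_X\otimes K_V).$$
Let $S=\{\xi=0\}$. On $X^\circ=X\setminus S$, the sheaf $V$ is a subbundle.

Let $T$ be a closed positive $(1,1)$-current. Write $T=\beta+dd^c\chi$, with $\beta$ smooth and $\chi$ quasi-psh. Fix a smooth metric $h$ on $K_V$, with curvature $\Theta_h$, and put
$$\theta=\Theta_h+\beta,\qquad \alpha=\{\theta\}=c_1(K_V)+\{T\}.$$
If $\xi=e_1\wedge\dots\wedge e_r\otimes\sigma$ at a point and $\Omega$ is a real $(1,1)$-form, set
$$|\xi|^2_\Omega=\det\big(\Omega(e_i,\bar e_j)\big)\,|\sigma|_h^2 .$$
The twisted Kähler–Einstein equation along $V$ is
$$e^{\chi}\,|\xi|^2_{\theta+dd^c\varphi}=e^{\varphi}.\tag{1.1}$$
On a leaf $L$ of a foliation, it says that $\omega_L=(\theta+dd^c\varphi)|_L$ satisfies $\operatorname{Ric}\omega_L=-\omega_L+T|_L$.

We use subsolutions in the viscosity sense, as in [EGZ]. A *subsolution* is an upper semicontinuous (usc) function $v:X^\circ\to[-\infty,\infty)$, bounded above near every point of $X$, with the following property. Whenever $q$ is $C^2$ near $x\in X^\circ$ and $v-q$ has a finite local maximum at $x$,
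$$(\theta+dd^cq)|_{V_x}\ge0\qquad\text{and}\qquad e^{\chi}|\xi|^2_{\theta+dd^cq}\ge e^{v}\quad\text{at }x.$$
The *Kähler–Einstein potential* of $(V,T)$ is
$$\varphi=\sup\{v: v\text{ is a subsolution}\}\quad\text{on }X^\circ.$$

For a foliation, $\varphi$ can be computed on each leaf separately (Lemma 6.1). Section 6 identifies it with the Aubin–Yau, Cheng–Yau and Poincaré metrics in the classical situations.

The function $\varphi$ may be identically $-\infty$, as for a linear foliation of a torus with $T=0$. This does not happen if $\alpha$ contains a current $\theta+dd^cv\ge\delta\omega$ with $\delta>0$ and $v\le\chi+\log|\xi|^2_\omega$, since $v+r\log\delta$ is then a subsolution.

Finally, let $\Sigma$ be the union of $S$ and the set where $T$ has positive Lelong number. Put $\widehat V_x=V_x$ for $x\notin\Sigma$, and $\widehat V_x=T_xX$ for $x\in\Sigma$. For compact $X$, we call $\alpha$ **nef along $V$** if, for each $\delta>0$, it contains a smooth form which is $\ge-\delta\omega$ on every $\widehat V_x$. When $V$ is a subbundle and $T$ is smooth, this condition involves only the directions in $V$.

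### 1.3. Results

**Theorem A.** *Let $X$ be a compact Kähler manifold, $V$ any distribution, and $T$ any closed positive $(1,1)$-current. Suppose that $\alpha=c_1(K_V)+\{T\}$ is nef along $V$. Then:*

*(a) $\alpha$ is nef on $X$;*

*(b) either $\varphi\equiv-\infty$, or $\varphi$ extends to a $\theta$-psh function on $X$.*

Part (b) follows from (a) and the next theorem, with $Y$ a point.

**Theorem B.** *Let $X$ be a Kähler manifold with a proper holomorphic submersion $p:X\to Y$ onto a Stein manifold. Let $V$ be any distribution on $X$, not necessarily related to $p$, and let $T$ be any closed positive $(1,1)$-current. Suppose that $\alpha$ is nef on every fibre of $p$. Then either $\varphi\equiv-\infty$, or $\varphi$ extends to a $\theta$-psh function on $X$.*

If $X$ itself is Stein, Theorem B needs no hypothesis on $\alpha$.

**Corollary C (foliations).** *Let $V$ be a nonsingular foliation of any rank on a compact Kähler manifold $X$, and let $\beta$ be a smooth closed semipositive $(1,1)$-form. Suppose that $c_1(K_V)+\{\beta\}$ contains a smooth form $\theta$ which is positive along the leaves. Then there is a bounded $\theta$-psh function $\varphi$ on $X$ such that, on every leaf $L$, the form $\omega_L=\theta|_L+dd^c(\varphi|_L)$ is a smooth complete Kähler metric with*
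$$\operatorname{Ric}\omega_L=-\omega_L+\beta|_L.$$
*The class $c_1(K_V)+\{\beta\}$ is nef, and it is Kähler if $\beta$ is a Kähler form.*

**Corollary D (fibrations).** *Let $p:X\to Y$ be a proper surjective holomorphic map from a Kähler manifold to a complex manifold of smaller dimension. Let $W\subsetneq Y$ be an analytic set containing the critical values, and let $V=\ker dp$. Let $T$ be any closed positive $(1,1)$-current such that $c_1(K_{X_y})+\{T\}|_{X_y}$ is nef for all $y\notin W$.*

*Then the Kähler–Einstein potentials $\varphi_y$ of the fibres $X_y$, $y\notin W$, either are all identically $-\infty$, or are the restrictions of one $\theta$-psh function $\varphi$ on $X$. The second case occurs if, for one $y\notin W$, the fibre class is Kähler and $e^{-\chi}$ is integrable on $X_y$.*

Here $K_{X/Y}=K_V+D$, where $D\ge0$ is the divisorial part of the zero scheme of $\Lambda^{\dim Y}dp$. In the second case, $\theta+dd^c\varphi+[D]$ is therefore a closed positive current in $c_1(K_{X/Y})+\{T\}$. If $T$ is smooth and the fibre classes are Kähler, this current is smooth over $Y\setminus W$ by the implicit function theorem. That special case is Păun's theorem.

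### 1.4. What is new

To my knowledge, Theorems A(b) and B are the first variation theorems for general foliations of rank at least two, and the first for non-integrable distributions. They imply, for instance, that if $\varphi$ is finite at one point of one leaf, then it is finite outside a pluripolar set.

Theorem A(a) is a transcendental counterpart of the statement that $K_V$-negative extremal rays are tangent to the foliation or come from its singularities. That statement is known for special classes of foliations on projective varieties; see for example [Sp, ACSS]. Here there is no restriction on rank or dimension, and no algebraicity or integrability hypothesis.

In Corollary D, the current $T$ is subject to no normal crossing, Lelong number or integrability condition, and the conclusion holds on every fibre over $Y\setminus W$.

Our results do not contain those of [LPWZ, LW] for big, non-nef classes on compact fibres, and we do not use them. In our generality such an extension is false: Example 6.3 shows that "nef" cannot be replaced by "big" in Theorem A(b).

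### 1.5. Method

We never differentiate the leafwise solutions in a transverse direction. Instead we solve an elliptic equation on $X$ which, up to two regularizing terms, reads
$$\det(\Omega|_V)\,(\det\Omega)^{\varepsilon}=e^{\psi-\chi},\qquad \Omega=\theta+dd^c\psi>0 .$$
Its solutions are $\theta$-psh by construction. The main point is a Chern–Lu inequality [Lu] for the linearized operator, which shows that the factor $(\det\Omega)^\varepsilon$ can be discarded as $\varepsilon\to0$.

In Section 5, the use of a uniform Schwarz lemma to stay inside the Kähler cone follows an idea of Wu–Yau [WY].

## 2. Standard tools

**(T1) Regularization** [D, Proposition 3.7 and its proof]. Let $K\subset X$ be compact and $\delta>0$. Near $K$ there is a quasi-psh function $\chi_\delta$ with
$$\chi(x)\le\chi_\delta(x)\le\sup_{B(x,\delta)}\chi+\delta,\qquad \beta+dd^c\chi_\delta\ge-\delta\omega .$$
The function $e^{\chi_\delta}$ is Hölder continuous and is smooth outside its zero set. That set is analytic, and $T$ has positive Lelong number at each of its points. The statement in [D] is for compact manifolds. Its proof glues the Bergman weights of finitely many balls by smooth cut-off functions, and applies unchanged near a compact set.

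**(T2) Bounded geometry** [CY]. A Kähler manifold $(M,\omega)$ has *bounded geometry* if every point is the image of the origin under a local biholomorphism from a fixed ball, called a quasi-chart, such that the pull-backs of $\omega$ are uniformly equivalent to the Euclidean metric and have uniformly bounded derivatives of each order. The spaces $C_b^{k,\gamma}$ and $C_b^\infty$ are defined by uniform bounds in quasi-charts.

Such a manifold has a smooth exhaustion function $\varrho\ge0$ with $dd^c\varrho\le C\omega$. We take $\varrho=0$ if $M$ is compact. We use three facts.

1. If $\phi\geq 0$ is a smooth strictly psh exhaustion function and $c$ is a regular value, then $\{\phi<c\}$ with the metric $-dd^c\log(c-\phi)$ has bounded geometry.
2. A uniformly elliptic operator $u\mapsto A^{j\bar k}u_{j\bar k}-cu$, with $C_b^{0,\gamma}$ coefficients and $c\ge1$, is an isomorphism $C_b^{2,\gamma}\to C_b^{0,\gamma}$. This follows from the maximum principle and interior Schauder estimates.
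3. For $f\in C_b^\infty$, the equation $(\omega+dd^cu)^{\dim M}=e^{u+f}\omega^{\dim M}$ has a solution $u\in C_b^\infty$ with $\omega+dd^cu$ uniformly equivalent to $\omega$. For compact $M$ this is the Aubin–Yau theorem.

**(T3) Evans–Krylov–Caffarelli estimate** [CC, Theorems 6.6 and 8.1]. Let $G(x,M)$ be uniformly elliptic and concave in the real symmetric matrix $M$, with
$$|G(x,M)-G(y,M)|\le C|x-y|^{\gamma}(1+|M|).$$
Then bounded solutions of $G(x,D^2u)=f\in C^{0,\gamma}$ in a ball satisfy interior $C^{2,\gamma'}$ estimates. The exponent $\gamma'\in(0,\gamma]$ depends only on $\gamma$, the dimension and the ellipticity constants.

**(T4) Stability of maxima** [CIL, §§4 and 6]. Let $v_j$ be usc functions, locally uniformly bounded above, and put $v=\lim_k(\sup_{j\ge k}v_j)^*$. Suppose that $q$ is continuous and $v-q$ has a finite strict local maximum at $x$. Then, along a subsequence, $v_j-q$ has local maxima at points $x_j\to x$ with $v_j(x_j)\to v(x)$. The same holds for $v=(\sup_i v_i)^*$, with the $v_j$ chosen from the family.

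A local maximum can be made strict by adding $|z-x|^4$ to $q$. Since $e^\chi$ is usc, both limit operations therefore preserve subsolutions.

## 3. An equation on the total space

In this section $(X,\omega)$ has bounded geometry and need not be connected, and $\theta\in C_b^\infty$. We assume:

**(H1)** There is $\psi_0\in C_b^\infty$ with $\omega_0:=\theta+dd^c\psi_0\ge m\omega$ for some $m>0$.

**(H2)** The semipositive tensor $\Xi=e^\chi h\,\xi\otimes\bar\xi$, a section of $\Lambda^rT_X\otimes\overline{\Lambda^rT_X}$, lies in $C_b^{0,\gamma_0}$ for some $\gamma_0\in(0,1)$. Its zero set $Z$ is nowhere dense, and $\chi$ is smooth on $X\setminus Z$.

The function
$$g=\chi+\log|\xi|_\omega^2$$
is bounded above and tends to $-\infty$ at $Z$. Since $\xi$ is holomorphic, $dd^c\log|\xi|^2_\omega\ge-\Theta_h-C\omega$. Together with $dd^c\chi\ge-\beta$, this gives
$$dd^cg\ge-\theta-C\omega\ge -C'\omega\quad\text{on }X\setminus Z.\tag{3.1}$$

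For $\Omega=\theta+dd^c\psi>0$, put
$$a=\big(e^\chi|\xi|^2_\Omega\big)^{1/r},\qquad b=e^{\psi_0/r},\qquad F=\log\frac{\Omega^n}{\omega_0^n},\qquad H=\operatorname{tr}_\Omega\omega .$$
Let $\Phi:\mathbb R\to\mathbb R$ be smooth and concave, with $\Phi(x)=x$ for $x\ge0$. Then $\Phi(x)\le x$ and $\Phi'\ge1$. The functions $\Phi_s(x)=(1-s)x+s\Phi(x)$, for $s\in[0,1]$, have the same properties.

For $0<\varepsilon\le1$, consider the equation
$$r\log(sa+b)+\varepsilon F=\Phi_s(\psi).\tag{$E_s$}$$
A *solution* is a function $\psi$ which lies in $C_b^{2,\gamma}$ for some $\gamma>0$, satisfies $(E_s)$, and has $\Omega\ge c\,\omega$ for some $c>0$. By Schauder theory, solutions are smooth on $X\setminus Z$.

For a $(1,1)$-form $\vartheta$ on $X\setminus Z$, let $\operatorname{tr}_V\vartheta$ be the trace of $\vartheta|_V$ with respect to $\Omega|_V$. Define
$$t=\frac{sa}{sa+b}\in[0,1),\qquad \operatorname{Tr}\vartheta=t\operatorname{tr}_V\vartheta+\varepsilon\operatorname{tr}_\Omega\vartheta,\qquad \mathcal Lu=\operatorname{Tr}(dd^cu).$$
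The operator $\mathcal L$ is the linearization of the left side of $(E_s)$. Note that
$$\operatorname{Tr}\Omega\le2n,\qquad \operatorname{Tr}\omega\ge\varepsilon H.$$
Let $C_0\ge0$ be an upper bound for the bisectional curvature of $\omega$.

**Lemma 3.1.** *Let $\psi$ solve $(E_s)$. Suppose that at a point $x\notin Z$,*
$$\Gamma:=tT+(1-t)\omega_0+(\Phi_s'(\psi)-1)\theta+\varepsilon\operatorname{Ric}\omega_0\ \ge\ \kappa\,\omega$$
*for some $\kappa\in\mathbb R$. Then at $x$,*
$$\mathcal L\log H\ \ge\ \min(\kappa,\kappa/n)\,H-\Phi_s'(\psi)-C_0\operatorname{Tr}\omega .$$

*Proof.* Let $\mathrm{Rm}$ be the curvature tensor of $\Omega$. Choose an $\Omega$-orthonormal basis $(e_i)$ of $T_xX$ whose first $r$ vectors span $V_x$. Define a Hermitian form by
$$\mathcal R(f,\bar f)=t\sum_{i\le r}\mathrm{Rm}(f,\bar f,e_i,\bar e_i)+\varepsilon\sum_{i\le n}\mathrm{Rm}(f,\bar f,e_i,\bar e_i).$$
The metric induced by $\Omega$ on $\det V$ has curvature $-dd^c\log|\xi|_\Omega^2-\Theta_h$. Curvature decreases in holomorphic subbundles, so
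$$\mathcal R\ge-t\big(dd^c\log|\xi|^2_\Omega+\Theta_h\big)+\varepsilon\operatorname{Ric}\Omega.\tag{3.2}$$

Apply $dd^c$ to $(E_s)$. The function $(u_1,u_2)\mapsto r\log(se^{u_1/r}+e^{u_2/r})$ is convex, and $\Phi_s$ is concave. Hence
$$t\,dd^c\big(\log|\xi|_\Omega^2+\chi\big)+(1-t)\,dd^c\psi_0+\varepsilon(\operatorname{Ric}\omega_0-\operatorname{Ric}\Omega)\le\Phi_s'(\psi)(\Omega-\theta).$$
Combining this with (3.2) and $T=\theta-\Theta_h+dd^c\chi$ gives
$$\mathcal R\ge\Gamma-\Phi_s'(\psi)\,\Omega.\tag{3.3}$$

Next choose an $\Omega$-orthonormal basis $(f_k)$ which diagonalizes $\omega$, with eigenvalues $\mu_k>0$. Then $H=\sum\mu_k$. The function $H$ is the squared norm of the identity, viewed as a holomorphic section of $\operatorname{Hom}\big((T_X,\Omega),(T_X,\omega)\big)$. The curvature inequality for the logarithm of the norm of a holomorphic section gives, for every vector $e$,
$$dd^c\log H(e,\bar e)\ge\frac1H\sum_k\mu_k\,\mathrm{Rm}(e,\bar e,f_k,\bar f_k)-C_0\,\omega(e,\bar e).$$
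Since $\Omega$ is Kähler, $\mathrm{Rm}(e,\bar e,f,\bar f)=\mathrm{Rm}(f,\bar f,e,\bar e)$. Applying $\operatorname{Tr}$ and then (3.3), we obtain
$$\mathcal L\log H\ge\frac1H\sum_k\mu_k\mathcal R(f_k,\bar f_k)-C_0\operatorname{Tr}\omega\ \ge\ \kappa\,\frac{\sum\mu_k^2}{H}-\Phi_s'(\psi)-C_0\operatorname{Tr}\omega .$$
Finally, $H^2/n\le\sum\mu_k^2\le H^2$. ∎

Integrability of $V$ was not used.

**Proposition 3.2.** *For each $\varepsilon\in(0,1]$, equation $(E_1)$ has a solution, and every solution satisfies $\psi\ge\psi_0$. If $\Phi(x)\equiv x$, then*
$$\Omega\ge\frac{\varepsilon}{C}\,\omega_0$$
*with $C$ independent of $\varepsilon$.*

*Proof.* We first estimate an arbitrary solution of $(E_s)$. All constants are independent of $s$ and of the solution. In Steps 1 and 2, they are also independent of $\varepsilon$ when $\Phi(x)\equiv x$.

*Step 1: $\psi_0\le\psi\le C$.* Let $\eta>0$ be small. At a maximum point of $\psi-\psi_0-\eta\varrho$ we have $\Omega\le2\omega_0$. The equation gives $\Phi_s(\psi)\le C$, and hence $\psi\le C$, at that point.

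At a minimum point of $\psi-\psi_0+\eta\varrho$ we have $\Omega\ge(1-C\eta)\omega_0$. At that point,
$$\psi\ge\Phi_s(\psi)\ge\psi_0+\varepsilon F\ge\psi_0-C\eta.$$
Letting $\eta\to0$ proves both bounds.

*Step 2: $H\le C/\varepsilon$.* Since $T\ge0$ and $\Phi_s'(\psi)$ is bounded, we have $\Gamma\ge-C\varepsilon\omega$. Here $C$ depends on $\varepsilon$ only through the term $(\Phi_s'-1)\theta$, which vanishes when $\Phi(x)\equiv x$. Lemma 3.1 and $\varepsilon H\le\operatorname{Tr}\omega$ give
$$\mathcal L\log H\ge-C\operatorname{Tr}\omega-C.$$
By (H1) and (3.1),
$$\mathcal L(\psi_0-\psi)\ge m\operatorname{Tr}\omega-2n,\qquad \mathcal L(g-\varrho)\ge-C\operatorname{Tr}\omega.$$
For a large constant $A$ and every $\eta\in(0,1]$, the function
$$Q=\log H+A(\psi_0-\psi)+\eta(g-\varrho)$$
therefore satisfies $\mathcal LQ\ge\operatorname{Tr}\omega-C$ on $X\setminus Z$.

The function $H$ is bounded, by the definition of a solution. So $Q$ attains its maximum at a point of $X\setminus Z$, and $\varepsilon H\le C$ at that point. Thus $Q\le\log(C/\varepsilon)$ everywhere. Let $\eta\to0$ and use Step 1. This gives $H\le C/\varepsilon$ on $X\setminus Z$, and then on $X$ by continuity.

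Since $\Omega\ge\omega/H$, the last assertion of the proposition follows.

*Step 3: the $C^{2,\gamma}$ estimate.* Fix $\varepsilon$. The equation gives
$$\varepsilon F\le\psi-\psi_0\le C.$$
This upper bound for the determinant and the lower bound of Step 2 give $C^{-1}\omega\le\Omega\le C\omega$. In each quasi-chart, $\Omega$ therefore takes values in a fixed compact convex set $\mathcal K$ of positive matrices. Moreover, $\psi$ and its Laplacian are bounded, so $\psi$ is bounded in $C^1$.

Write the left side of $(E_s)$ as $G(x,\Omega)$. For fixed $x$, the function $a$ is either zero or a constant multiple of $\det(\Omega|_{V_x})^{1/r}$. Hence $G$ is concave in $\Omega$. The term $\varepsilon F$ makes it uniformly elliptic on $\mathcal K$.

To study the dependence on $x$, write $a=\langle\Xi,\Lambda^r\Omega\rangle^{1/r}$. This expression and all its $\Omega$-derivatives are homogeneous of degree $1/r$ in $\Xi$, and smooth at nonzero semipositive $\Xi$. They are therefore $1/r$-Hölder on the cone of semipositive tensors, uniformly for $\Omega\in\mathcal K$. Since $b$ is bounded away from zero, $G$ and all its $\Omega$-derivatives are uniformly $C^{0,\gamma_0/r}$ in $x$.

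Following Y. Wang [W], define for real symmetric matrices $M$
$$\widetilde G(x,M)=\min_{B\in\mathcal K}\Big[G(x,B)+D_\Omega G(x,B)\big(\theta(x)+M^{1,1}-B\big)\Big],$$
where $M\mapsto M^{1,1}$ sends a real Hessian to the corresponding complex Hessian. This operator satisfies the hypotheses of (T3). By concavity, $\widetilde G(x,D^2\psi)=G(x,\Omega)=\Phi_s(\psi)$. Thus all solutions are uniformly bounded in $C_b^{2,\gamma_1}$, for a fixed $\gamma_1\in(0,\gamma_0/r]$.

*Step 4: existence.* The function $\psi_0$ solves $(E_0)$. By Step 3 and the Arzelà–Ascoli theorem, the set of $s$ for which $(E_s)$ is solvable is closed.

By the regularity of $G$ just shown, $(s,\psi)\mapsto G(x,\Omega)-\Phi_s(\psi)$ is a $C^1$ map into $C_b^{0,\gamma_1}$ near each solution in $C_b^{2,\gamma_1}$. Its derivative in $\psi$ is $\mathcal L-\Phi_s'(\psi)$, where $t=0$ on $Z$. This is an isomorphism by (T2). So the set of solvable $s$ is also open, and it contains $1$. ∎

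## 4. Proof of Theorem B

Suppose first that $\dim Y>0$. Choose a smooth strictly psh exhaustion function $\phi\ge0$ of $Y$ and regular values $c_j\uparrow\infty$, and put $X_j=\{\phi\circ p<c_j\}$. If $Y$ is a point, put $X_j=X$.

Let $\chi_j$ be the function given by (T1) near $\overline{X_j}$, with $\delta=1/j$. Since $\chi$ is usc,
$$\limsup_j\chi_j(x_j)\le\chi(x)\quad\text{whenever }x_j\to x.\tag{4.1}$$

### Step 1. Approximate solutions

For each $j\ge2$ we construct $\varepsilon_j\in(0,1/j]$ and $\psi_j\in C^2(X_j)$, tending to $+\infty$ at $\partial X_j$, such that $\Omega_j=\theta+\omega/j+dd^c\psi_j>0$ and
$$e^{\chi_j}|\xi|^2_{\Omega_j}\le e^{\psi_j+1/j}\quad\text{on }X_j,\tag{4.2}$$
$$e^{\psi_j}\le e^{1/j}\Big(\frac{\Omega_j^n}{\omega^n}\Big)^{\varepsilon_j}\Big[\big(e^{\chi_j}|\xi|^2_{\Omega_j}\big)^{1/r}+\frac1j\Big]^r\quad\text{on }X_{j-1}.\tag{4.3}$$

Fix $j$. On $X_j$ put
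$$\varrho=\log\frac{c_j}{c_j-\phi\circ p},\qquad \widetilde\omega=\omega+dd^c\varrho,$$
with $\varrho=0$ if $Y$ is a point.

The manifold $(X_j,\widetilde\omega)$ has bounded geometry. Indeed, cover $\overline{X_j}$ by finitely many product charts for $p$. As quasi-charts, take products of small balls in the fibre coordinates with the quasi-charts of $\{\phi<c_j\}$ from (T2), uniformly shrunk. By the Cauchy estimates, functions and forms which are smooth on $\overline{X_j}$ lie in $C_b^\infty$. Since $d\varrho$ is bounded and $dd^c\varrho\in C_b^\infty$, all derivatives of $\varrho$ of positive order are bounded in these quasi-charts.

The class of $\theta+\omega/j$ is Kähler on each fibre of $p$. Extend Kähler potentials from fibres to nearby fibres, and glue them with a partition of unity on $Y$. This gives a smooth function $u$ near $\overline{X_j}$ such that $\theta+\omega/j+dd^cu$ is positive on the fibres. The form $dd^c\varrho$ dominates a positive multiple of $p^*dd^c\phi$. Hence, for large $N\ge2r$ and some $m>0$,
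$$\omega_0:=\theta+\omega/j+N\,dd^c\varrho+dd^cu\ \ge\ m\,\widetilde\omega .$$
Subtract a constant from $u$ so that $e^{(u+N\varrho)/r}\le1/j$ on $X_{j-1}$.

We apply Section 3 on $(X_j,\widetilde\omega)$ with
$$\widetilde\theta=\theta+\omega/j+N\,dd^c\varrho,\qquad\widetilde\chi=\chi_j-N\varrho,\qquad\psi_0=u,\qquad\Phi(x)=x .$$
The twisting current is $\widetilde\theta-\Theta_h+dd^c\widetilde\chi=\beta+\omega/j+dd^c\chi_j\ge0$, and (H1) holds by construction.

To check (H2), note that $\widetilde\omega\le Ce^{2\varrho}\omega$, so $e^{-N\varrho}|\xi|^2_{\widetilde\omega}$ is bounded. In a quasi-chart centred at $x$, the holomorphic coefficients of $e^{-N\varrho(x)/2}\xi$ are therefore uniformly bounded. Hence $e^{-N\varrho}h\,\xi\otimes\bar\xi\in C_b^\infty$. The remaining factor $e^{\chi_j}$ is uniformly Hölder, so (H2) holds.

Let $\widetilde\psi$ be the solution given by Proposition 3.2, and put $\psi_j=\widetilde\psi+N\varrho$. This function tends to $+\infty$ at $\partial X_j$, and
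$$e^{\psi_j}=\Big(\frac{\Omega_j^n}{\omega_0^n}\Big)^{\varepsilon}\Big[\big(e^{\chi_j}|\xi|^2_{\Omega_j}\big)^{1/r}+e^{(u+N\varrho)/r}\Big]^r .$$
By Proposition 3.2 and $\omega_0\ge m\omega$,
$$\Big(\frac\varepsilon C\Big)^{n\varepsilon}\le\Big(\frac{\Omega_j^n}{\omega_0^n}\Big)^{\varepsilon}\le m^{-n\varepsilon}\Big(\frac{\Omega_j^n}{\omega^n}\Big)^{\varepsilon},$$
where $C$ and $m$ do not depend on $\varepsilon$. Both $(\varepsilon/C)^{n\varepsilon}$ and $m^{-n\varepsilon}$ tend to $1$ as $\varepsilon\to0$. A small enough $\varepsilon=\varepsilon_j$ gives (4.2) and (4.3).

### Step 2. Every subsolution satisfies $v\le\psi_j+1/j$ on $X_j\setminus S$

We may assume that $v\not\equiv-\infty$ on $X_j\setminus S$. Put $\ell=\log|\xi|^2_\omega$. For small $\eta>0$, we have $\eta\,dd^c\ell\ge-\omega/j$ on $X_j\setminus S$.

The function $v+\eta\ell-\psi_j$ tends to $-\infty$ at $S$ and at $\partial X_j$. So it has a finite maximum at some $x\in X_j\setminus S$. The test function $q=\psi_j-\eta\ell$ satisfies $\theta+dd^cq\le\Omega_j$. By (4.2), at $x$ we have
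$$e^{v}\le e^\chi|\xi|^2_{\theta+dd^cq}\le e^{\chi_j}|\xi|^2_{\Omega_j}\le e^{\psi_j+1/j}.$$
Hence $v+\eta\ell-\psi_j\le1/j+\eta\sup_{X_j}\ell$ on $X_j\setminus S$. Let $\eta\to0$.

### Step 3. Passage to the limit

Let $\{|z|<1\}\Subset X$ be a coordinate ball, and put $w=-4n\log(1-|z|^2)$. For large $j$, the function $\psi_j-w$ has a maximum in this ball. At the maximum point, $\Omega_j\le C(1-|z|^2)^{-2}\omega$, so (4.3) gives $e^{\psi_j}\le Ce^{w}$, with $C$ independent of $j$. Thus the $\psi_j$ are locally uniformly bounded above.

Define
$$\psi=\lim_{k\to\infty}\big(\sup_{j\ge k}\psi_j\big)^* .$$
Locally this is a decreasing limit of $(\theta+\omega/k)$-psh functions. So $\psi$ is $\theta$-psh on $X$ or identically $-\infty$. By Step 2, $\varphi\le\psi$ on $X^\circ$.

It remains to show that $\psi$ is a subsolution. Suppose that $\psi-q$ has a finite strict local maximum at $x\in X^\circ$, and take points $x_j\to x$ as in (T4). At $x_j$,
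$$0<\Omega_j\le\theta+\omega/j+dd^cq.$$
In particular $\theta+dd^cq\ge0$ at $x$. By (4.3), at $x_j$ we have
$$e^{\psi_j}\le e^{1/j}C^{\varepsilon_j}\Big[\big(e^{\chi_j}|\xi|^2_{\theta+\omega/j+dd^cq}\big)^{1/r}+\frac1j\Big]^r .$$
Let $j\to\infty$ and use (4.1). We obtain $e^{\psi}\le e^{\chi}|\xi|^2_{\theta+dd^cq}$ at $x$.

So $\psi$ is a subsolution, and $\psi=\varphi$ on $X^\circ$. ∎

## 5. Proof of Theorem A

Only (a) remains. Fix $\delta>0$. We show that $\alpha+3\delta\{\omega\}$ is Kähler.

Replace $\chi$ by the function $\chi_\delta$ of (T1), and $\beta$ by $\beta+3\delta\omega$. Then (H2) holds, and $Z$ is contained in the original set $\Sigma$. By hypothesis, the new class contains a smooth form which is $\ge2\delta\omega$ on every $\widehat V_x$. By the $\partial\bar\partial$-lemma, we can change $h$ so that this form is $\theta$. Thus, for some open neighbourhood $U$ of $Z$,
$$T\ge\delta\omega,\qquad \theta|_V\ge2\delta\,\omega|_V\ \text{ on }X\setminus Z,\qquad\theta\ge\delta\omega\ \text{ on }U.\tag{5.1}$$

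Put $\theta_\lambda=\theta+\lambda\omega$, and fix $\lambda_1>0$ with $\theta_{\lambda_1}>0$. Let $\lambda\in[0,\lambda_1]$ be such that $\{\theta_\lambda\}$ is Kähler. We apply Section 3 to $\theta_\lambda$ and $T+\lambda\omega$, which also satisfy (5.1). The function $g$ does not depend on $\lambda$.

Call a constant *uniform* if it is independent of $\lambda$ and of the data $\psi_0,\Phi,\varepsilon$ chosen below. It suffices to prove:

> $(*)$ The class $\{\theta_\lambda\}$ contains a smooth form $\ge c\,\omega$, with $c>0$ uniform.

Indeed, $\{\theta_{\lambda'}\}$ is then Kähler for all $\lambda'>\lambda-c$. Starting from $\lambda_1$, we reach $\lambda=0$ in finitely many steps.

Choose $C_1\ge0$ with $dd^cg\ge-C_1\omega$ and $\theta\ge-C_1\omega$. Define the uniform constants
$$A=(C_0+C_1+1)/\delta,\qquad C_2=1+2nA.$$

### Step 1. Cho of $\psi_0$

Take a smooth $u$ with $\theta_\lambda+dd^cu>0$. For small $\eta>0$, the function $u+\eta g$ is strictly $\theta_\lambda$-psh on $X\setminus Z$ and tends to $-\infty$ at $Z$. Constants are strictly $\theta_\lambda$-psh on $U$.

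Let $\psi_0$ be a regularized maximum of $u+\eta g$ and a very negative constant. It is smooth, and $\omega_0=\theta_\lambda+dd^c\psi_0\ge m\omega$ for some $m\in(0,\delta]$. It is constant on an open neighbourhood $U_0\subset U$ of $Z$, so $\omega_0\ge\delta\omega$ on $U_0$. After subtracting a constant, we may assume
$$\psi_0\le0,\qquad e^{(g-\psi_0)/r}\ge2C_2\quad\text{on }X\setminus U_0.\tag{5.2}$$
The constant $m$ is not uniform.

### Step 2. A uniform Schwarz lemma

**Claim.** *There are a uniform $C$ and an $\varepsilon>0$, depending on $\lambda$ and $\psi_0$ but not on $\Phi$, with the following property. Every solution of $(E_1)$ with $\Phi'(\psi)=1$ on $X\setminus U$ satisfies*
$$\psi\le C,\qquad H\le Ce^{A\operatorname{osc}\psi},\qquad\varepsilon F\ge-1.\tag{5.3}$$

At a maximum point of $\psi$ we have $\Omega\le\theta_\lambda\le C\omega$. There $a\le C$, $b\le1$, and $\varepsilon F\le1$ for small $\varepsilon$. This proves the first bound.

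For $0<\eta\le1$, let $x\notin Z$ be a maximum point of
$$Q=\log H-A\psi+\eta g.$$
Write $\tau=\operatorname{tr}_V\omega$. Then
$$\operatorname{Tr}\omega=t\tau+\varepsilon H,\qquad -\mathcal L\psi=\operatorname{Tr}\theta_\lambda-\operatorname{Tr}\Omega\ge\delta t\tau-C_1\varepsilon H-2n .$$
Put $\kappa_0=\delta$ if $x\in U_0$, and $\kappa_0=t\delta+(1-t)m$ otherwise. In both cases $\kappa_0\ge m$. Take $\varepsilon$ so small that
$$\varepsilon\operatorname{Ric}\omega_0\ge-\frac m4\,\omega,\qquad(C_0+C_1+AC_1)\,\varepsilon\le\frac m{4n}.$$

The coefficient $\Phi'(\psi)-1$ vanishes outside $U$, and $\theta_\lambda\ge\delta\omega$ on $U$. So at $x$,
$$\Gamma\ge\Big(\tfrac34\kappa_0+(\Phi'(\psi)-1)\delta\Big)\omega.$$
Lemma 3.1 now gives, at $x$,
$$0\ge\mathcal LQ\ge\frac{\kappa_0}{2n}H+(\Phi'(\psi)-1)\Big(\frac{\delta H}n-1\Big)+t\tau-C_2 .$$

Suppose that $H(x)\ge n/\delta$. Then $\kappa_0H\le2nC_2$ and $t\tau\le C_2$ at $x$. The arithmetic–geometric mean inequality on $V_x$ gives $a\tau\ge re^{g/r}$, and hence
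$$C_2\ge t\tau=\frac{a\tau}{a+b}\ge r(1-t)\,e^{(g-\psi_0)/r}.$$
If $x\notin U_0$, then (5.2) forces $t\ge1/2$. So $\kappa_0\ge\delta/2$ whether or not $x\in U_0$, and
$$H(x)\le4nC_2/\delta.$$
This bound also holds if $H(x)<n/\delta$.

Using $Q\le Q(x)$ and letting $\eta\to0$, we obtain the second bound in (5.3).

Finally, $\psi_0\le\psi\le C$. So $\Omega\ge\omega/H$ gives a lower bound for $F$ which is independent of $\varepsilon$ and $\Phi$. Decreasing $\varepsilon$ gives the third bound. This proves the Claim, and we fix such an $\varepsilon$.

### Step 3. A solution with uniformly bounded oscillation

Choose, independently of $\lambda$, a number $\eta_0>0$ and a smooth function $\zeta:X\to[0,2\eta_0]$ such that
$$\zeta=0\ \text{ near }Z,\qquad\zeta=2\eta_0\ \text{ on }X\setminus U,\qquad dd^c\zeta\ge-\delta\omega .$$
Let $P$ be a smooth concave nondecreasing function with $P=0$ on $[0,\infty)$ and $P(-\eta_0)<\min\psi_0-1$.

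For $R\ge0$, let $\psi^R$ solve $(E_1)$ with $\Phi=\Phi^R$, where $\Phi^R(x)=x+P(x+R)$. Call $R$ *good* if $\psi^R\ge-R$ on $X\setminus U$. All large $R$ are good, since $\psi^R\ge\psi_0$.

Let $R$ be good. The Claim applies, so
$$\Phi^R(\psi^R)\ge r\log(a+b)-1.\tag{5.4}$$
The right side is at least $\min\psi_0-1$. By the choice of $P$,
$$\psi^R>-R-\eta_0\quad\text{on }X.\tag{5.5}$$

Let $x$ be a minimum point of $\psi^R-\zeta$. There are two cases.

- If $\zeta(x)=0$, the minimum is at least $-R-\eta_0$, by (5.5).
- If $\zeta(x)>0$, then $g(x)$ is uniformly bounded below. Also $\Omega\ge\theta_\lambda+dd^c\zeta\ge\delta\omega$ on $V_x$. By (5.4), $\psi^R(x)\ge g(x)+r\log\delta-1$. So the minimum is at least $-R_0$, for a uniform $R_0\ge0$.

Consequently, every good $R\ge R_0$ satisfies the stronger inequality
$$\psi^R\ge-R+\eta_0\quad\text{on }X\setminus U.\tag{5.6}$$

If $0\le R'\le R$, then $\psi^{R'}\ge\psi^R$. Indeed, the left side of $(E_1)$ is increasing in $\Omega$. At a maximum point of $\psi^R-\psi^{R'}$ we therefore have
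$$\Phi^R(\psi^R)\le\Phi^{R'}(\psi^{R'})\le\Phi^R(\psi^{R'}),$$
and $\Phi^R$ is strictly increasing.

By this monotonicity and (5.6), if $R\ge R_0$ is good, then so is $\max(R-\eta_0,R_0)$. Hence $R_0$ is good.

By (5.3) and (5.5), the oscillation of $\psi^{R_0}$ is uniformly bounded. The second bound in (5.3) then gives
$$\theta_\lambda+dd^c\psi^{R_0}\ge2c\,\omega$$
with $c>0$ uniform. Approximating $\psi^{R_0}$ in $C^2$ by smooth functions proves $(*)$. ∎

## 6. Leaves and fibres

Suppose that $V$ is a foliation, and let $L\subset X^\circ$ be a leaf. On $L$ we have $|\xi|^2_\Omega=\Omega^r/\mu_L$ for a smooth volume form $\mu_L$. So (1.1) becomes
$$(\theta+dd^cv)^r=e^{v-\chi}\mu_L .$$
Subsolutions on $L$ are defined as in §1.2, using the leaf topology and test functions on $L$.

**Lemma 6.1.** *The restriction $\varphi|_L$ is the supremum of those subsolutions on $L$ which are bounded above on $L\cap K$ for every compact $K\subset X$.*

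*Proof.* Work in a flow box with coordinates $(z,w)$ and plaques $\{w=\text{const}\}$.

Let $v$ be a subsolution on $X^\circ$. Since $dd^c|w|^2$ vanishes on $V$, each $v-k|w|^2$ with $k\ge0$ is a subsolution in the box. By (T4), so is their decreasing limit, which equals $v$ on $\{w=0\}$ and $-\infty$ elsewhere. Testing with functions of $z$ shows that $v|_{\{w=0\}}$ is a subsolution on that plaque. Thus $v|_L$ is a subsolution on $L$.

Conversely, let $v$ be a subsolution on $L$ with the stated bound. Extend it by $-\infty$, and let $v^*$ be its usc regularization on $X^\circ$. The restriction of $v$ to one plaque, extended by $-\infty$, is a subsolution in the box. The function $v^*$ is the regularized supremum of these functions, so it is a subsolution by (T4). Hence $v\le v^*\le\varphi$ on $L$. ∎

**Proof of Corollary C.** Take $\chi=0$, and choose $h$ with $\Theta_h=\theta-\beta$. A finite cover of $X$ by flow boxes shows that $(L,\theta|_L)$ has bounded geometry and that $\log(\mu_L/\theta^r)\in C_b^\infty$. By (T2), equation (1.1) has a bounded smooth solution $\varphi_L$ on $L$. The corresponding metric is uniformly equivalent to $\theta|_L$, hence complete.

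Let $v\not\equiv-\infty$ be a subsolution on $L$ which is bounded above, and let $\varrho$ be an exhaustion function of $L$ as in (T2). At a maximum point of $v-\varphi_L-\eta\varrho$ we have $e^v\le(1+C\eta)^re^{\varphi_L}$. Letting $\eta\to0$ gives $v\le\varphi_L$. By Lemma 6.1, $\varphi|_L=\varphi_L$.

Theorem A shows that the class is nef and that $\varphi$ is $\theta$-psh. The function $\varphi$ is bounded below, because a very negative constant is a subsolution. If $\beta$ is Kähler, apply Theorem A(a) to $\beta-\delta\omega$ with $\delta$ small. This shows that the class is Kähler. ∎

**Proof of Corollary D.** Define $\varphi$ on $p^{-1}(Y\setminus W)$ by $\varphi|_{X_y}=\varphi_y$. Let $B\subset Y\setminus W$ be a coordinate ball. By Lemma 6.1, $\varphi$ is the Kähler–Einstein potential of $(V,T)$ on each component of $p^{-1}(B)$. By Theorem B and the connectedness of $p^{-1}(Y\setminus W)$, it is $\theta$-psh or identically $-\infty$ there.

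To extend $\varphi$ across $p^{-1}(W)$, it suffices to bound it above locally on $X$. Take a coordinate ball $\{|z|<1\}\Subset X$, and put $w=-2r\log(1-|z|^2)$. Let $y\notin W$, and let $v$ be a subsolution on the compact fibre $X_y$ which is finite somewhere in the ball. Then $v-w$ attains a finite maximum on $X_y\cap\{|z|<1\}$. At the maximum point,
$$e^v\le e^\chi|\xi|^2_{\theta+dd^cw}\le C(1-|z|^2)^{-2r}=Ce^w,$$
with $C$ independent of $y$ and $v$. Hence $\varphi\le w+\log C$, and $\varphi$ extends.

For the last assertion, suppose that $\{\theta\}|_{X_y}$ is Kähler and that $e^{-\chi}$ is integrable on $X_y$. Choose smooth functions $\chi_k\downarrow\chi|_{X_y}$. Let $v_k$ be the Aubin–Yau solution of
$$(\theta+dd^cv_k)^r=e^{v_k-\chi_k}\mu_{X_y}.$$
By the maximum principle, the $v_k$ decrease and dominate every subsolution. Their limit is a subsolution by (T4), as in Step 3 of Section 4. So $v_k\downarrow\varphi_y$; that is, $\varphi_y$ is the usual singular twisted Kähler–Einstein potential.

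Integrating the equation gives
$$e^{\max v_k}\ \ge\ \int_{X_y}\theta^r\Big/\int_{X_y}e^{-\chi}\mu_{X_y}\ >\ 0 .$$
Hence $\varphi_y\not\equiv-\infty$. ∎

**Remark 6.2 (rank one).** Let $r=1$ and $T=0$, with $\beta=\chi=0$. Locally, $\xi$ is a holomorphic vector field. Its flow gives discs of uniform radius in the leaves, so its Poincaré length is locally bounded on $X$.

By Lemma 6.1 and the Ahlfors–Schwarz lemma, $e^\varphi$ is the squared Poincaré length of $\xi$ on the hyperbolic leaves of $X^\circ$, and is zero on the other leaves. In this case, Theorem A(b) is Brunella's theorem for nef $K_V$. Brunella also treats non-nef $K_V$, after adding certain ends to the leaves [B2].

**Example 6.3 (bigness is not enough).** Let $C$ be a compact curve of genus at least $2$. Let $\pi:X\to C\times C$ be the blow-up of a point $(o,y_0)$, with exceptional curve $E$. Let $p:X\to C$ be induced by the second projection, and let $V=\ker dp$. Take $T=p^*\omega_C$ for a Kähler form $\omega_C$, with $\chi=0$. Then $\alpha$ is the sum of $\{E\}$ and the pull-back of a Kähler class, so it is big.

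The form $T$ vanishes along the leaves, so the description of $\varphi$ in Remark 6.2 applies. On the fibres over $y\ne y_0$, the potential $\varphi$ is given by the Poincaré metric of $C$. On the leaf $(C\setminus\{o\})\times\{y_0\}$, it is given by the strictly larger Poincaré metric of $C\setminus\{o\}$.

Near a point of that leaf, $\varphi$ agrees with a smooth function almost everywhere but not everywhere. It is therefore not quasi-psh.
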